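\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\sP}{\mathsf P}
\newcommand{\sD}{\mathsf D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}

\title{Global Solutions and Self-Similar Blow-up for Compressible Navier-Stokes Equations with Spherical Symmetry and Free Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a spherically symmetric ball of barotropic gas with constant viscosities and a stress-free boundary. For every adiabatic exponent $\gamma>1$, strong solutions are global if one scale-invariant quantity, containing no derivative of the data, is small. We also find the exact rates of expansion and decay. For every $\gamma\ge 21/4$ we show that a size restriction is necessary: the density can become infinite at the centre in finite time, both with a density jump and with a physical vacuum at the boundary. The singularity is modelled on a smooth, exactly self-similar solution of the viscous equations, which we construct by shooting. Earlier implosions with constant viscosities require $\gamma<1+2/\sqrt3$.
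\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Description and Background}

A viscous gas with pressure $P=\rho^\gamma$, $\gamma>1$, moving radially in a ball of radius $R(t)$ in $\mathbb R^3$, satisfies
\begin{equation}\label{NS}
\begin{cases}
(r^2\rho)_t+(r^2\rho u)_r=0,\\
\rho(u_t+uu_r)+P_r=\nu\,(u_r+2u/r)_r,
\end{cases}\qquad 0<r<R(t),
\end{equation}
where $\nu=2\mu+\lambda$. We assume $\mu>0$ and $3\lambda+2\mu>0$, so that $\kappa:=4\mu/(3\nu)\in(0,1)$. The boundary conditions are
\begin{equation}\label{BC}
u(0,t)=0;\qquad \dot R=u,\quad P=\nu u_r+2\lambda u/r\quad\text{at }r=R(t).
\end{equation}
Put $a=1/\gamma$, $\beta=(1+a)/2$ and $b=1+\beta$. The problem is invariant under the scaling of Lei and Xin \cite{LX},
\begin{equation}\label{scal}
(\rho,u)(r,t)\mapsto (s^a\rho,\,s^{1-\beta}u)(s^\beta r,st),
\end{equation}
so we may take $R(0)=1$.

Liu \cite{Liu} constructed global strong solutions, regular up to the centre and the boundary, for $\mu,\lambda>0$. He requires the energy and two weighted norms of the initial acceleration to be small, with a threshold depending on bounds for the density and the velocity gradient. We ask how much of this smallness can be removed, and whether all of it can.

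For the Cauchy problem, Huang, Li and Xin \cite{HLX} need only small energy, relative to higher norms of the data. Scale-invariant conditions involving $\|\nabla u_0\|_{L^2}$ were found by Li \cite{Li} and Wen \cite{Wen}; see also \cite{XZ}. For free boundaries, large radial data are allowed when the viscosities depend suitably on the density: see \cite{LZ,HMN} in two dimensions and Chen, Zhang and Zhu \cite{CZZ} in two and three.

In the opposite direction, Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} constructed implosions in $\mathbb R^3$ for $1<\gamma<1+2/\sqrt3$, outside a countable set. The exponents $7/5$ and $5/3$, non-radial data and heat conduction are treated in \cite{BCG,SWWZ,CGSS,GH}. These works perturb smooth Euler profiles, and the restriction on $\gamma$ makes viscosity negligible at the singularity. Backward self-similar solutions of the viscous heat-conducting system were excluded under smallness assumptions in \cite{GIL}. We know of no earlier implosion from regular data for \eqref{NS} with $\gamma\geq1+2/\sqrt3$, and of none for the free boundary problem.

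Our global result rests on a formula for the density along particle paths, in the manner of Kazhikhov and Shelukhin \cite{KS}, and on the weighted estimates used in \cite{Liu}. Our singular solution is invariant under \eqref{scal}, so inertia, pressure and viscosity all enter at leading order. We shoot with the central pressure. When it is small, the orbit approaches the inviscid collapsing cavity studied by Hunter \cite{Hu} and Lazarus \cite{La}. When it is large, the orbit stays subsonic. The profile lies between these two behaviours. It is a canard in the language of \cite{SW}, although we use no result of that theory. We then transfer it to a ball by adjusting finitely many parameters in the data, following the topological scheme of \cite{MRRS,BCG}. Here the maximum principle replaces their high-order energy estimates.

Sections \ref{sec:ap} and \ref{sec:ge} prove global existence. Section \ref{sec:ss} constructs the profile, and Section \ref{sec:bu} proves blow-up.

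\subsection{Lagrangian Reformulation and Main Results}

Let $r(x,t)$ be the position of the particle starting at $x\in[0,1]$, and let $v=r_t$. We write $f_r=f_x/r_x$ and $dr=r_x\,dx$, and set
\[
j=\frac{r^2r_x}{x^2},\qquad \rho=\frac{\rho_0}{j},\qquad D=\frac{j_t}{j}=v_r+\frac{2v}r,\qquad \Pi=P-\nu D .
\]
The problem becomes
\begin{equation}\label{Lag}
(x/r)^2\rho_0v_t+\Pi_x=0,\qquad v|_{x=0}=0,\qquad (\Pi+4\mu v/r)|_{x=1}=0 .
\end{equation}
The data $(\rho_0,u_0)$ are \emph{admissible} if they satisfy the boundary conditions, $\rho_0>0$ on $[0,1)$, and
\[
P_0=\rho_0^\gamma\in H^1(0,1),\qquad u_0\in H^2(0,1),\qquad \int_0^1\frac{\Pi_x(x,0)^2}{\rho_0}\,dx<\infty .
\]
These are the hypotheses of \cite{Liu} for strong solutions, without smallness. A solution is \emph{strong} if, on compact time intervals, $r_x$ has a positive lower bound and
\[
r,v\in L^\infty_tH^2_x,\qquad \sqrt{\rho_0}\,v_t\in L^\infty_tL^2_x,\qquad v_t\in L^2_tH^1_x .
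\]
By Hardy's inequality, this includes all the regularity asserted for strong solutions in \cite{Liu}. Put
\[
\bar\rho=\max\rho_0,\quad e_0=\frac{\rho_0u_0^2}2+\frac{P_0}{\gamma-1},\quad
\mathcal E_0=\int_0^1e_0x^2\,dx,\quad \mathcal F_0=\int_0^1e_0\,dx .
\]
We write $f\asymp g$ if $f/g$ lies between two positive constants.

\begin{thm}[Global existence]\label{T1}
Let $\gamma>1$. There is $\varepsilon=\varepsilon(\gamma,\mu,\lambda)>0$ such that admissible data with
\begin{equation}\label{small}
\bar\rho^{\,2}\,\mathcal E_0\,\mathcal F_0\le\varepsilon
\end{equation}
generate a unique global strong solution. The functions $x^2/(r^2r_x)$, $v/r$ and $v_x/r_x$ are bounded uniformly in $x$ and $t$, and
\begin{equation}\label{rates}
R(t)\asymp(1+t)^{\frac1{3\gamma}},\qquad \frac1{P(x,t)}\asymp t+\frac{(1+t)^\kappa}{P_0(x)},
\end{equation}
with constants depending on the data.
\end{thm}

The left side of \eqref{small} is invariant under \eqref{scal}. Since $\mathcal F_0$ is bounded in terms of $\bar\rho$ and $\|u_0\|_\infty$, the theorem contains the global existence of strong solutions in \cite{Liu}, with no smallness of the acceleration. The estimates for classical solutions in \cite[Section 2.4]{Liu} start from the three pointwise bounds above and use no further smallness; we do not revisit them.

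\begin{thm}[Self-similar solution]\label{T2}
Let $\gamma\ge21/4$. The system \eqref{NS} has a solution, smooth on $\mathbb R^3\times(-\infty,0)$, of the form
\begin{equation}\label{ans}
\rho=(-t)^{-a}\varrho(y),\qquad u=(-t)^{\beta-1}U(y),\qquad y=r/(-t)^\beta,
\end{equation}
with $\varrho(y)\asymp(1+y)^{-\frac2{\gamma+1}}$ and $|U(y)|\le C(1+y)^{-\frac{\gamma-1}{\gamma+1}}$.
\end{thm}

\begin{thm}[Blow-up]\label{T3}
Let $\gamma\ge21/4$. There are admissible data whose strong solution has a finite lifespan $T$ and satisfies
\[
\lim_{t\uparrow T}(T-t)^{1/\gamma}\rho(0,t)=\varrho(0)>0,\qquad \sup_{t<T}\,(T-t)\|D(t)\|_\infty<\infty .
\]
The data can be chosen smooth on the closed ball with $\rho_0>0$. They can also be chosen smooth in the open ball with a physical vacuum, that is, $\rho_0(1)=0$ and $-\infty<(\rho_0^{\gamma-1})_x(1)<0$.
\end{thm}

Thus global regularity for arbitrary data is false. If the radius is not normalized, \eqref{scal} makes the energy of these singular solutions arbitrarily small.

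We do not decide whether \eqref{small} can be dropped for $1<\gamma<21/4$. The number $21/4$ comes from an explicit barrier and is not claimed to be optimal. Some restriction in the construction is needed, however: for $\gamma=3$ the polynomial $g$ in \eqref{ode} is nonnegative, and every orbit of our family has increasing density.

\section{A Priori Estimates}\label{sec:ap}

In this section $(r,v)$ is a strong solution. Until Section \ref{sec:reg}, constants depend only on $\gamma,\mu,\lambda$.

\subsection{Basic Energy Estimates}

Let $\cV=\{f\in H^1(0,1):f(0)=0\}$. The weak form of \eqref{Lag} is
\begin{equation}\label{weak}
\int\rho v_t\varphi\,dr+B(v,\varphi)=\int P\varphi_r\,dr\qquad(\varphi\in\cV),
\end{equation}
where $B(f,\varphi)=\nu\int(f_r+2f/r)\varphi_r\,dr-4\mu f(1)\varphi(1)/R$. Integration by parts gives
\begin{align}
B(f,f)&=\nu\int\Big(f_r^2+\frac{f^2}{r^2}\Big)dr+(\nu-4\mu)\frac{f(1)^2}R,\label{B1}\\
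B(f,r^2f)&\ge(1-\kappa)\nu\Big\{\int(r^2f_r^2+2f^2)\,dr+2Rf(1)^2\Big\}.\label{B2}
\end{align}
For \eqref{B2}, the braces equal $\int(f_r+2f/r)^2r^2dr$, which is at least $3Rf(1)^2$ by Cauchy's inequality. Taking $\varphi=r^2v$ in \eqref{weak} yields the following.

\begin{lm}\label{L1}
$\displaystyle\sup_t\int\rho v^2r^2dr+\int\Big\{\int(r^2v_r^2+v^2)\,dr+Rv(1,t)^2\Big\}dt\le C\mathcal E_0$.
\end{lm}

\subsection{Uniform Estimates}

We make the a priori assumption
\begin{equation}\label{apr}
N(t):=\sup_{s\le t}\int\rho|v|\,dr+\int_0^t\!\!\int\frac{\rho v^2}r\,dr\,ds\le\frac\nu2 .
\end{equation}

\begin{lm}\label{L2}
Assume \eqref{apr} and let $A(t)=\int_0^tR^{-3\kappa\gamma}ds$. Then
\begin{equation}\label{rep}
j\asymp R^{3\kappa}(1+P_0A)^a,\qquad R^{3(1-\kappa)}\asymp\int_0^1(1+P_0A)^ax^2dx .
\end{equation}
Moreover $R\ge c$, $r\ge cx$, $\rho\le C\rho_0$, and $\iint P^2\,dr\,dt\le C\mathcal F_0$.
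\end{lm}

\begin{proof}
Integrating \eqref{Lag} from the boundary gives $\Pi=\Theta_t-4\mu\dot R/R$, where
\[
\Theta=\int_0^t\!\!\int_r^R\rho v_t\,dr\,ds=\Big[\int_r^R\rho v\,dr\Big]_0^t+2\int_0^t\!\!\int_r^R\frac{\rho v^2}r\,dr\,ds .
\]
By \eqref{apr}, $|\Theta|\le\nu$. Solving $\nu(\ln j)_t=P_0j^{-\gamma}-\Pi$, we find
\[
j^\gamma=R^{3\kappa\gamma}e^{-\gamma\Theta/\nu}\Big(1+\frac\gamma\nu P_0\int_0^tR^{-3\kappa\gamma}e^{\gamma\Theta/\nu}ds\Big).
\]
Together with $r^3=3\int_0^xjx^2dx$, this gives \eqref{rep} and the pointwise bounds. Finally,
\[
P^2r_x=P_0^2j^{1-2\gamma}(x/r)^2\le CP_0^2(1+P_0A)^{a-2}\dot A ,
\]
and the time integral of the right side is at most $CP_0$.
\end{proof}

\begin{lm}\label{L3}
If $\varepsilon$ is small enough, \eqref{small} implies that throughout the lifespan $N\le\nu/4$ and
\begin{equation}\label{west}
\sup_t\int\rho v^2dr+\iint\Big(v_r^2+\frac{v^2}{r^2}\Big)dr\,dt\le C\mathcal F_0 .
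\end{equation}
\end{lm}

\begin{proof}
Assume \eqref{apr} and take $\varphi=v$ in \eqref{weak}:
\[
\frac12\frac d{dt}\int\rho v^2dr+B(v,v)=\int Pv_r\,dr-\int\frac{\rho v^3}r\,dr .
\]
Since $v^2/r\le\int v_r^2dr$, the cubic term is at most $\frac\nu2\int v_r^2dr$. Now \eqref{B1}, Lemmas \ref{L1} and \ref{L2}, and $\mathcal E_0\le\mathcal F_0$ give \eqref{west}. Splitting at $r=l$ and optimizing in $l$, we get
\[
\int\rho|v|\,dr\le C\bar\rho^{1/2}\big((l\mathcal F_0)^{1/2}+(\mathcal E_0/l)^{1/2}\big)\le C\varepsilon^{1/4}.
\]
The same bound holds at $t=0$ without \eqref{apr}. Cauchy's inequality also gives $\iint\rho v^2r^{-1}dr\,dt\le C\bar\rho(\mathcal E_0\mathcal F_0)^{1/2}\le C\varepsilon^{1/2}$. Hence $N\le\nu/4$, and continuity in time removes the assumption \eqref{apr}.
\end{proof}

\subsection{Regularity}\label{sec:reg}

\begin{lm}\label{L4}
Under \eqref{small}, $\|D\|_\infty$ is bounded independently of time.
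\end{lm}

\begin{proof}
Constants may now depend on the data. Let
\[
w=v_t,\qquad \cN(f)=\int\Big(f_r^2+\frac{f^2}{r^2}\Big)(1+r^2)\,dr .
\]
Then $\int\cN(v)\,dt\le C$, and $\|f\|_\infty^2+Rf(1)^2\le C\cN(f)$. Since $R\ge c$, \eqref{B1} and \eqref{B2} give a constant $\Lambda$ with $B(f,(1+\Lambda r^2)f)\ge c\,\cN(f)$. Put $Y=\int\rho w^2(1+\Lambda r^2)\,dr$. We have
\begin{equation}\label{Dform}
\nu D=P-\int_r^R\rho w\,dr+\frac{4\mu v(1,t)}R,\qquad \frac vr=\frac1{r^3}\int_0^rDr^2dr .
\end{equation}
As $\kappa<1$ and $\int\rho\,dr\le C$, it follows that $\|D\|_\infty\le C(1+Y^{1/2})$.

Differentiating \eqref{weak} in time gives
\[
\int\rho\Big(w_t-\frac{2vw}r\Big)\varphi\,dr+B(w,\varphi)=\int Q\varphi_r\,dr-\frac{4\mu v^2\varphi}{r^2}\Big|_{x=1},
\]
where
\begin{equation}\label{Q}
Q=\nu(v_r^2+2v^2/r^2)-\gamma PD .
\end{equation}
Note that $|Q|\le C(1+\|D\|_\infty)(|v_r|+|v/r|)$. With $\varphi=(1+\Lambda r^2)w$ we obtain
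\begin{align*}
\tfrac12\dot Y+c\,\cN(w)&\le\int\frac{\rho v}r(1+2\Lambda r^2)w^2dr+\int Q\varphi_r\,dr-\frac{4\mu v^2\varphi}{r^2}\Big|_{x=1}\\
&\le C(1+Y^{1/2})\,\cN(v)^{1/2}\cN(w)^{1/2}.
\end{align*}
Thus $\dot Y\le C(1+Y)\cN(v)$, and Gr\"onwall's inequality bounds $Y$.
\end{proof}

\section{Global Existence}\label{sec:ge}

\subsection{Local Well-posedness}

Here we allow any initial position $r(\cdot,0)\in H^2\cap\cV$ with $\min r_x>0$, under the same conditions on $\rho_0$, $v(\cdot,0)$ and $\Pi(\cdot,0)$.

\begin{lm}\label{L5}
There is a unique maximal strong solution. If its lifespan is finite, then $D$ is unbounded. Among solutions with data bounded in the norms above and with $D$ uniformly bounded on $[0,T]$, convergence of $(r,v)(\cdot,0)$ in $H^1$ implies convergence of $(r,v)$ in $C([0,T];C^1)$.
\end{lm}

\begin{proof}
Freeze a path $r$ with the given initial value and $|r_{xt}|\le K$, and regard \eqref{weak} as a linear equation for $v$. By Hardy's inequality, $B$ is bounded on $\cV$. By \eqref{B1}, Ehrling's lemma and the positivity of $\rho_0$ on $[0,1)$,
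\[
B(f,f)\ge c\|f\|_\cV^2-C\int\rho_0f^2dx .
\]
Use Galerkin's method with a first space containing $v(\cdot,0)$. The differentiated equation gives
\begin{equation}\label{loc}
\frac d{dt}\int\rho v_t^2dr+c\|v_t\|_\cV^2\le C_K\Big(1+\int\rho v_t^2dr+\|v\|_\cV^2\Big).
\end{equation}
For $t\le T(K)$, this bounds $\int\rho v_t^2dr+\|v\|^2_\cV$ independently of $K$. Then \eqref{Dform} bounds $\|v_x\|_\infty$ by a constant, which we take as $K$. So $r\mapsto r(\cdot,0)+\int_0^tv$ preserves the class of paths.

For two paths, test the difference of the equations with the difference $\tilde v$ of the velocities. If $\tilde r$ is the difference of the paths, Hardy's inequality gives
\[
\sup_t\int\rho_0\tilde v^2dx+\int\|\tilde v\|_\cV^2dt\le C\|\tilde v(0)\|_{L^2}^2+C\int\|\tilde r\|_\cV^2dt .
\]
The map is therefore a contraction in $C([0,T];\cV)$ for small $T$. The same inequality gives uniqueness and continuous dependence in these norms.

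Next, $\Pi\in L^\infty_tH^1_x$ by \eqref{Lag}. The equation $\nu(\ln j)_t=P_0j^{-\gamma}-\Pi$ then gives $j,j_t\in L^\infty_tH^1_x$. The formulas $(r/x)^3=3\int_0^1j(sx)s^2ds$ and $r_x=j(x/r)^2$ give $r,v\in L^\infty_tH^2_x$, and interpolation gives the stated convergence. Finally, a bound for $D$ on a finite interval bounds $r_x^{\pm1}$ and $v_x$. By \eqref{loc} it bounds all the quantities that determine the local existence time, so the solution continues.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

Lemmas \ref{L2}--\ref{L5} and \eqref{Dform} give global existence and the uniform bounds. By \eqref{rep}, $R^{3(1-\kappa)}\asymp(1+A)^a$, so $\dot A\asymp(1+A)^{-\kappa/(1-\kappa)}$. Hence $1+A\asymp(1+t)^{1-\kappa}$ and $(1+t)^\kappa A\asymp t$. Substitution in \eqref{rep} gives \eqref{rates}.\hfill$\square$

\section{Self-Similar Solutions}\label{sec:ss}

From now on $\gamma\ge21/4$. Thus $0<a\le4/21$ and $1/2<\beta<3/5$.

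\subsection{The Profile Equations}

Insert \eqref{ans} into \eqref{NS} and set
\[
W=\beta+\frac Uy,\quad q=a+U_y+\frac{2U}y,\quad J=\frac{\varrho y^2W}\nu,\quad \sP=\frac{\varrho^\gamma}\nu,\quad {}'=\frac d{d\theta}=Wy\frac d{dy}.
\]
The mass equation becomes $\varrho'=-q\varrho$, and the momentum equation becomes $(q-\sP)'=J(Wq-g(W))$. Altogether,
\begin{equation}\label{ode}
\begin{gathered}
W'=W(q+b-3W),\qquad J'=(b-W)J,\qquad \sP'=-\gamma q\sP,\\
q'=J(Wq-g(W))-\gamma\sP q,\qquad g(W)=2(W-W_-)(W-W_+),
\end{gathered}
\end{equation}
with $W_-=\beta/2$ and $W_+=1-\beta$. We also put $W_*=\beta-2a/(3-a)$, so that
\[
W_-<\beta^2<W_+<W_*<\tfrac12<b/3 .
\]

For $p\ge0$, the equilibrium $(W,J,\sP,q)=(b/3,0,p,0)$ has eigenvalues $-b$, $2b/3$, $0$ and $-\gamma p$. Its unstable manifold is a smooth graph over $J$. The \emph{orbit $p$} is the branch $J>0$, normalized by $Je^{-2b\theta/3}\to1$ as $\theta\to-\infty$. It depends continuously on $p$. For $p>0$, the formulas
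\begin{equation}\label{rec}
\varrho=(\nu\sP)^a,\qquad y^2=\frac{\nu J}{\varrho W},\qquad U=(W-\beta)y
\end{equation}
give a profile, and $\varrho$ and $U/y$ are smooth functions of $y^2$ at the centre.

An orbit \emph{escapes} when $W$ first reaches $4/5$, and we stop it there. Until then $J'\ge J/2$. Introduce
\begin{gather*}
V=\beta-W,\qquad S=\gamma\sP/J,\qquad Z=(SW^\gamma)^{1/(\gamma+1)},\\
\Phi=q/J,\qquad H=W+aS-\Phi,\qquad \Delta=H-2\beta Z .
\end{gather*}
The number $Z$ lies between $W$ and $S$. Direct differentiation gives
\begin{gather}
q'=J[(W-S)q-g(W)],\qquad S'=S(W-b-\gamma q),\label{qS}\\
Z'=\frac{3-a}{1+a}(W_*-W)Z,\qquad H'=(1+V)(\beta-H)-2V^2,\label{slow}\\
\Delta'=g(Z)+(W-Z)\big(3\beta-2(W-Z)\big)-(b-W)\Delta,\label{Del}\\
W'=W(J\Phi+b-3W),\qquad \Phi=W+aZ^{\gamma+1}W^{-\gamma}-H.\label{fast}
\end{gather}
For fixed $H$ and $Z>0$, $\Phi$ is strictly convex in $W$, with minimum $-\Delta$ at $W=Z$. At a critical point of $W$,
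\begin{equation}\label{W2}
W''=WJ\big[(W-\beta)(W+1-\beta)-S(3W-b)\big].
\end{equation}

Since $(J(H-\beta))'=-2JV^2$, and $V^2/(1+V)<\beta^2/b$ for $0<W\le4/5$, we have
\begin{equation}\label{Hb}
H_1:=\beta(1-\beta)/b\le H\le\beta+p/J .
\end{equation}
It follows from \eqref{slow} and \eqref{fast} that an orbit which does not escape is global, with $W>0$.

\begin{lm}\label{L6}
Until $W$ first reaches $W_+$, we have $q<0$ and $W<b/3$. At that time $p\le aJ$. At an escape time, $W'>0$ and $Z<W$. In particular, the set of escaping $p$ is open, and the escape time is continuous on it.
\end{lm}

\begin{proof}
The first inequalities hold near $\theta=-\infty$, and they persist while $g(W)>0$. On this part of the orbit $\sP W^\gamma$ is nondecreasing. Hence at $W=W_+$ we have $\sP\ge p(b/3W_+)^\gamma\ge p(1+a)^\gamma\ge2p$. There \eqref{Hb} gives $\sP-p\le JV+q\le aJ$. So $p\le aJ$, and $H\le\beta+a$ from then on.

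At an escape time $q>0$. At the last preceding zero of $q$ we have $g(W)\le0$, so $aS=H-W\le\beta/2+a<1/2$. Afterwards $S$ decreases, $W$ crosses $W_*$ exactly once, and $Z$ decreases after that crossing. At escape, therefore,
\[
S\le\tfrac\gamma2(5/8)^\gamma<\tfrac14 ,
\]
and so $Z<W$. If $W'=0$ there, the bracket in \eqref{W2} would exceed $0.24-0.9/4>0$. This is impossible at a first arrival from below.
\end{proof}

\begin{lm}[Trapping]\label{L7}
Let $z_*\in(W_+,W_*)$. For every small $\delta>0$ there is $J_*$ such that an orbit which enters
\[
\{J>J_*,\ Z>z_*,\ W<Z,\ \Delta>\delta,\ \Phi<\delta\}
\]
never escapes. We call such an orbit \emph{trapped}; this is an open condition on $p$. All large $p$ are trapped.
\end{lm}

\begin{proof}
We check each face of the region.
\begin{itemize}
\item On $Z=z_*$, we have $Z'>0$.
\item On $\Delta=\delta$, we have $W+aZ^{\gamma+1}W^{-\gamma}-2\beta Z\le2\delta$. So $Z-W\to0$ uniformly as $\delta\to0$, and $\Delta'>0$ by \eqref{Del}.
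\item On $W=Z$, we have $(W-Z)'\le C-z_*\delta J<0$.
\item On $\Phi=\delta$, we have $a(S-W)\ge\Phi+\Delta\ge2\delta$. Hence $\Phi'=-J(S-W)\Phi-g-(b-W)\Phi<0$.
\end{itemize}
So $W<Z$ persists, and Lemma \ref{L6} excludes escape.

For large $p$, consider the time at which $J=\sqrt p$. By Lemma \ref{L6}, $W$ has not yet reached $W_+$, so $\Phi<0$ and $S\ge\gamma\sqrt p$. Thus $Z$ and $\Delta$ are large, and the orbit is trapped.
\end{proof}

\subsection{Limit Orbits}

Take bounded parameters $p_n$ and times $\theta_n\to\infty$. Suppose that the orbits do not escape before $\theta_n$, and put $I=(-\infty,0]$. If they never escape, we may take $I=\mathbb R$. Use $t=\theta-\theta_n$ as time. Then $J_n\to\infty$ locally uniformly.

Equation \eqref{fast} has the following consequence for large $J$. A level $W>0$ at which $\Phi\neq0$ can be crossed only in the direction of the sign of $\Phi$, and a compact range of such levels is traversed in time $O(1/J)$. If $Z$ is bounded below, the range may extend down to $W=0$.

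In particular, if $\Delta$ stays below a negative constant for a fixed time, the orbit escapes. With \eqref{slow} and \eqref{Hb}, this bounds $Z_n$. A subsequence of $(H_n,Z_n)$ therefore converges locally uniformly on $I$ to a \emph{limit orbit} $(H,Z)$, with
\[
H_1\le H\le\beta,\qquad \Delta\ge0 .
\]
Either $Z>0$ everywhere or $Z\equiv0$. Let $W_s\le Z\le W_u\le H$ be the two roots of $\Phi$; for $Z=0$, put $W_s=0$ and $W_u=H$.

\begin{lm}\label{L8}
Along a further subsequence, the following statements hold.
\begin{enumerate}
\item[(i)] $W_s-o(1)\le W_n\le W_u+o(1)$ locally uniformly in the interior of $I$.
\item[(ii)] Each component of $\{\Delta>0\}$ consists of a \emph{supersonic arc} followed by a \emph{subsonic arc}, either of which may be empty. Inside them $W_n$ converges locally uniformly to $W=W_u$ and to $W=W_s$, respectively.
\item[(iii)] At a zero of $\Delta$ we have $g(Z)\le0$, with equality in the interior of $I$.
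\item[(iv)] Suppose that $\Delta>0$, $W\le W_*$ and $Z\le W_+$ at a point $t_1$ of a supersonic arc, possibly its right endpoint. Then the arc begins at a finite time $t_0$, where $\Delta=0$ and $Z(t_0)=W_-<Z(t_1)$.
\end{enumerate}
\end{lm}

\begin{proof}
If $W_n$ is a fixed distance above $W_u$, it escapes in time $o(1)$. If it is a fixed distance below $W_u$, it reaches any given neighbourhood of $W_s$ in time $o(1)$, and stays near $W_s$ while $\Delta>0$. This proves (i) and (ii). By (i) and \eqref{Del}, at each of its zeros the nonnegative function $\Delta$ has derivative $g(Z)$, one-sided at the endpoint of $I$. This proves (iii).

On a supersonic arc, and on a subsonic arc with $Z>0$, \eqref{slow} holds with $H=W+aS$. Therefore
\begin{equation}\label{Harc}
H'=(1+V)\Big(\frac{V(1-V)}{1+V}-aS\Big).
\end{equation}
The fraction is concave in $V$. At $W=0$ and $W=W_*$ it equals $H_1$ and $6a(1-a)/(9-a^2)$, and both exceed $aW_+$. On a supersonic arc $S\le Z$. Hence $H'\ge c>0$ as long as $W\le W_*$ and $Z\le W_+$.

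These two inequalities persist backward in time. Indeed, $Z'\ge0$, and at $W=W_*$ we have $Z'=0$ and $H'>0$, so $W_u'>0$. Since $H\ge H_1$, the arc begins at a finite time $t_0$, where $\Delta=0$ by (ii). Then $0<Z(t_0)<Z(t_1)\le W_+$, and (iii) gives $Z(t_0)=W_-$.
\end{proof}

Consider a subsonic arc with $Z>0$, so that $S>W>0$. Differentiating $\Phi=0$ shows that
\begin{equation}\label{red}
W'=W(q+b-3W),\qquad S'=S(W-b-\gamma q),\qquad q=-\frac{g(W)}{S-W}.
\end{equation}
If the arc extends to $t=-\infty$ with $Z\le W_+$, then \eqref{slow} gives
\begin{equation}\label{cav}
Z,W\to0,\qquad H\to H_1,\qquad S\to\gamma H_1\qquad(t\to-\infty).
\end{equation}

We use straight lines in the $(W,S)$ plane as barriers. For $\varsigma>0$, let $F_\pm(W,\varsigma)$ be the value of
\[
S'+(2\varsigma-1)W'=S(W-b-\gamma q)+(2\varsigma-1)W(q+b-3W)
\]
on the line $S-W=2\varsigma(W_\pm-W)$, where $q=(W-W_\mp)/\varsigma$.

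\begin{lm}\label{L9}
We have $F_+(W,\gamma/5)<0$ on $[0,W_+]$ and $F_-(W,\gamma/4)>0$ on $[0,W_-]$. Also $F_-(W_-,\varsigma)>0$ for all $\varsigma\ge\gamma/4$.
\end{lm}

\begin{proof}
Let $d=W_+-W_-\in(0,1/4)$. The polynomial $F_+(\cdot,\gamma/5)$ is quadratic, with leading coefficient $(2\gamma/5-1)(1+5a)>0$. Its values at $0$ and $W_+$ are
\[
\tfrac{2\gamma}5W_+\big(\tfrac32\beta-1\big)<0,\qquad W_+\big(-2\beta-5d+(\tfrac25-a)(5d+2)\big)<0 .
\]

Next, $2aF_-(W,\gamma/4)=c_0+c_1W+c_2W^2$, where
\[
c_0=\tfrac18(1+a)(1-5a),\qquad c_1=\tfrac14-\tfrac74a-4a^3,\qquad c_2=4a(1-2a).
\]
If $a\le1/6$, then $c_0\ge7/288$ and $c_1>-1/16$. This suffices because $W_-<3/10$. If $1/6\le a\le4/21$, then $c_0>1/144$, $c_1>-1/9$ and $c_2\ge4/9$. This suffices because $\frac1{144}-\frac W9+\frac49W^2\ge0$.

Finally,
\[
F_-(W_-,\varsigma)/W_-=-2-2d+(\gamma+1)d/\varsigma+(2-\beta)\varsigma ,
\]
which is increasing for $\varsigma\ge\gamma/4$.
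\end{proof}

\begin{lm}\label{L10}
No limit orbit has a point with $\Delta=0$ and $Z=W_-$.
\end{lm}

\begin{proof}
Suppose that $t_1$ is such a point. By Lemma \ref{L8}(i) and (iii), $Z<W_-$ and $\Delta>0$ just before $t_1$. By (iv), the last arc $(t_2,t_1)$ is subsonic. On it $W<Z<W_-$. The function $\varsigma=(S-W)/(2(W_--W))$ satisfies
\[
2(W_--W)\,\varsigma'=F_-(W,\varsigma).
\]

Suppose that $\varsigma\ge\gamma/4$ at some time. By Lemma \ref{L9}, this persists. Then $|q|\le0.4$ and $b-3W\ge0.7$, so near $t_1$ we have $W'\asymp1$ and $S'=O(1)$. Thus $W_--W\asymp t_1-t$ and $\varsigma$ is bounded. But Lemma \ref{L9} now gives $\varsigma'\ge c/(t_1-t)$, a contradiction.

So $\varsigma<\gamma/4$ on the whole arc. If $t_2=-\infty$, then \eqref{cav} gives $\varsigma\to\gamma W_+/b>\gamma/4$. Hence $t_2$ is finite. As $Z(t_2)<W_-$, we have $\Delta(t_2)>0$, so $t_2$ is the right endpoint of a supersonic arc. There
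\[
W_u\le H\le(1+a)W_s+\tfrac12(W_--W_s)\le\beta^2<W_* .
\]
Lemma \ref{L8}(iv) gives $Z(t_2)>W_-$, again a contradiction.
\end{proof}

\subsection{The Shooting Argument}

\begin{lm}\label{L11}
Some orbit with $p>0$ escapes.
\end{lm}

\begin{proof}
For $p=0$ we have $S=Z=0$, and \eqref{W2} shows that $W$ decreases for all time. If its limit were positive, a limit orbit would be supersonic with constant $H=W<\beta$, contrary to \eqref{Harc}. So $W\to0$.

Suppose that no orbit with $p>0$ escapes. Choose a small $z_0>0$ such that $\Phi\le-H_1/4$ whenever $W=H_1/2$ and $Z\le z_0$. Fix a time at which the orbit $p=0$ has $W<H_1/2$ and $JH_1/4>b$. For small $p>0$, the inequality $W<H_1/2$ holds from that time until $Z$ reaches $z_0$. By \eqref{slow}, this happens at a finite time $\theta_p$, and $\theta_p\to\infty$ as $p\to0$.

Shifting by $\theta_p$, we obtain a limit orbit on $\mathbb R$ with $Z>0$ and a subsonic arc $(-\infty,t_1)$ satisfying \eqref{cav}. Put
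\[
G=S-W-\tfrac{2\gamma}5(W_+-W).
\]
Since $H_1<\frac25W_+$, we have $G<0$ near $-\infty$. By Lemma \ref{L9}, $G<0$ on the whole arc. Hence $W<W_+$, and $Z$ grows at least exponentially. So $t_1$ is finite and $\Delta(t_1)=0$.

By Lemmas \ref{L8}(iii) and \ref{L10}, both $W$ and $S$ tend to $W_+$ at $t_1$, so $G\to0$. Near $t_1$ we have $q\ge5a(W-W_-)$ by \eqref{red}, and the expression for $G'$ is decreasing in $q$. Therefore
\[
\limsup_{t\uparrow t_1}G'\le F_+(W_+,\gamma/5)<0 .
\]
This contradicts $G<0$ and $G\to0$.
\end{proof}

\begin{lm}\label{L12}
There is $\theta_0$ such that on every escaping orbit, all zeros of $W-W_*$ with $\theta\ge\theta_0$ are simple.
\end{lm}

\begin{proof}
The escaping parameters are bounded, by Lemma \ref{L7}. If the lemma fails, we obtain a limit orbit on $(-\infty,0]$ with $W_n(0)=W_*$ and $q_n(0)=3W_*-b<0$. Since $\Phi_n(0)\to0$, the number $W_*$ is a root of $\Phi$ at $t=0$. There are four cases.
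\begin{itemize}
\item If $Z(0)>W_*$, then $\Delta(0)>0$, and the orbits are trapped for large $n$.
\item If $Z(0)=W_*$, then $\Delta(0)=0$, contrary to Lemma \ref{L8}(iii).
\item If $Z(0)\le W_+$, then $\Delta(0)>0$ and $W_n(0)=W_u(0)$. So $0$ ends a supersonic arc, and Lemma \ref{L8}(iv) contradicts Lemma \ref{L10}.
\item If $W_+<Z(0)<W_*$, follow the orbits forward. By \eqref{qS}, $q_n'\le-cJ_n$ as long as $W_n\ge Z_n$. Thus $W_n$ falls below $Z_n$ in time $o(1)$, with $q_n<0$. Meanwhile $Z_n$ and $\Delta_n$ change by $o(1)$. Since $\Delta(0)>0$, the orbits are trapped for large $n$.
\end{itemize}
Escaping orbits cannot be trapped, so every case is impossible.
\end{proof}

\begin{lm}\label{L13}
Some orbit with $p>0$ is global and satisfies $W\to\beta$ and $S\to0$.
\end{lm}

\begin{proof}
The set of escaping $p>0$ is open, bounded and nonempty. Let $p_*$ be the right endpoint of one of its components. The orbit $p_*$ neither escapes nor is trapped.

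We claim that on this orbit $W-W_*$ eventually stops changing sign. Otherwise, choose $\theta_1\ge\theta_0$ with $W(\theta_1)\ne W_*$. For $p<p_*$ close to $p_*$, count the zeros of $W-W_*$ between $\theta_1$ and the escape time. By Lemmas \ref{L6} and \ref{L12}, this number is finite and locally constant, hence constant. But the escape time tends to infinity as $p\uparrow p_*$, and each sign change of the orbit $p_*$ persists for nearby $p$. So the number is unbounded, which proves the claim.

Consequently $Z$ is eventually monotone, with a finite limit $Z_\infty$. Take any limit orbit of $p_*$ on $\mathbb R$.

Suppose that $Z_\infty>0$. By \eqref{slow}, $W_n\to W_*$ in $L^1_{\rm loc}$. By Lemma \ref{L8}, $W_*$ is then a root of $\Phi$ at all times, $H$ is constant, and $\Delta>0$. Now \eqref{Harc} gives $S=6(1-a)/(9-a^2)>W_*$. The limit orbit is thus subsonic with $Z>W_*$, and $p_*$ is trapped. This is a contradiction.

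So $Z_\infty=0$, and $W\ge W_*$ eventually. Every limit orbit is then supersonic, with $W=H\in[W_*,\beta]$ and $V'=-V(1-V)$ on all of $\mathbb R$. This forces $V\equiv0$. Hence $W\to\beta$ and $S\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

Take the orbit of Lemma \ref{L13}. Put $\alpha=W-S$, $\sD=q-a$ and $\sD_*=g(W)/\alpha-a$. Since $g(\beta)=a\beta$, the quantity $\sD_*$ is a smooth function of $(V,S)$ near $(0,0)$ and vanishes there. We have
\[
\sD'=J\alpha(\sD-\sD_*),\qquad V'=-W(\sD+3V),\qquad \alpha\to\beta .
\]
Thus $\sD\to0$, because otherwise $\sD\to\pm\infty$, contrary to $V\to0$. It follows that $\sP\to0$.

The function $k=J(\beta-H)$ satisfies $JV=k+\sP-q$, so $k'=2V(k+O(1))$. Hence $k$ grows more slowly than any exponential, and $V$ decays exponentially. In turn $k$ is bounded. Therefore $V,S=O(J^{-1})$ and $J\asymp e^\theta$ as $\theta\to\infty$.

A bounded solution of $E'=J\alpha E+O(J^{1-n})$, $n\geq1$, is $O(J^{-n})$, as one sees by integrating from infinity. Apply this successively to
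\[
\sD,\qquad \sD-\sD_*,\qquad \sD-\sD_*-\sD_*'/(J\alpha),
\]
with $n=1,2,3$. We obtain $\sD,\sD',\sD''=O(J^{-1})$. Consequently $\sP\asymp e^{-\theta}$ and $y\asymp e^{\beta\theta}$. The formulas \eqref{rec} now prove the theorem.\hfill$\square$

\medskip
We record bounds for this solution, marked by hats, in the mass coordinate $m=\int_0^r\rho s^2ds$. Let $\tau=-t$ and $\ell=\tau+m^{1/b}$. The mass equation gives $m=\tau^b\varrho y^3W/b$, which is a constant multiple of $\tau^be^{b\theta}$. Hence $\ell\asymp\tau(1+e^\theta)$ and $m\partial_m=b^{-1}\partial_\theta$. Also $\hat\rho\hat r^2\asymp\tau J$ and $\hat\Pi=\nu(\sP-\sD)/\tau$. The first two $\theta$-derivatives of $\sP-\sD$ are $O(\min(J,J^{-1}))$ on $\mathbb R$. Therefore
\begin{equation}\label{ref}
\begin{gathered}
\hat P\asymp\ell^{-1},\qquad \hat r^3\asymp m/\hat\rho,\qquad |\hat D|+|\hat\Pi|+|\hat v/\hat r|\le C\ell^{-1},\\
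|\hat r\hat\Pi_m|+|\hat\rho\hat r^4\hat\Pi_{mm}|\le C\ell^{-2}.
\end{gathered}
\end{equation}

\section{Finite Time Blow-up}\label{sec:bu}

\subsection{The Perturbation Equations}

We work with $m\in[0,M]$ and $t\in[-1,0)$, without normalizing the radius. The symbol $\|\cdot\|$ denotes the supremum norm in $m$. Write $\langle f\rangle_m=3r^{-3}\int_0^mf\rho^{-1}dm'$ for the volume average, so that $v/r=\langle D\rangle_m/3$. Taking the divergence of the momentum equation gives
\begin{equation}\label{Pieq}
P_t=-\gamma PD,\qquad \Pi_t=L\Pi+Q,\qquad L=\nu(\rho r^4\partial_m^2+4r\partial_m),
\end{equation}
with $Q$ as in \eqref{Q}. The boundary condition is $\Pi(M)=\kappa\langle\Pi-P\rangle_M$.

In Eulerian variables, $\partial_t-L$ is the operator $\partial_t+\mathbf u\cdot\nabla-\nu\operatorname{div}(\rho^{-1}\nabla)$ on a ball in $\mathbb R^3$. So the weak maximum principle applies, with the centre as an interior point. A vacuum at the boundary causes no difficulty: the flux $r^4\Pi_m=-r^2v_t$ lies in $L^2_tH^1_x$, and the truncations used as test functions vanish on the boundary.

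Fix a smooth function $\chi:[0,1)\to(0,1]$ equal to $1$ on $[0,1/2]$. We take $\chi\equiv1$ for a density jump, and $\chi(s)=(1-s)^a$ near $s=1$ for a physical vacuum. In both cases $1/\chi$ is integrable. Put
\[
z=(z_1,z_2)=(\Pi-\hat\Pi,\,P-\hat P),\qquad \psi=\ln\frac{\rho}{\chi(m/M)\hat\rho},
\]
and extend $z$ by zero for $m>M$. Then $\psi_t=(z_1-z_2)/\nu$ and
\[
(\partial_t-L)z_1=F:=(L-\hat L)\hat\Pi+Q-\hat Q .
\]

\begin{lm}\label{L14}
If $|\psi|\le1$ and $M^{-1/b}\le\delta\le1$, then
\begin{gather}
|F|+|\partial_tz_2|\le C(\ell^{-1}+\|z\|+\delta)(\|z\|+\delta),\label{Fest}\\
|z_1(M)|\le\kappa\langle|z_1|+|z_2|\rangle_M+C\delta .\label{bdry}
\end{gather}
\end{lm}

\begin{proof}
We have $\rho\le C\hat\rho$, $r\asymp\hat r$ and $\langle\ell^{-1}\rangle_m\le C\ell^{-1}$. For $m\le M/2$, \eqref{ref} gives $|\rho/\hat\rho-1|+|r/\hat r-1|\le C\ell\|z\|$. Comparing the two averages then gives $|v/r-\hat v/\hat r|\le C\|z\|$. These bounds and \eqref{ref} imply \eqref{Fest}.

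For $m\ge M/2$ we have $\ell^{-1}\le C\delta$. There $|(L-\hat L)\hat\Pi|\le C\ell^{-2}$, and $P$, $D$, $v/r$ are all $O(\|z\|+\delta)$. This again gives \eqref{Fest}. The boundary condition gives \eqref{bdry}.
\end{proof}

The linearized system on the half-line $m>0$ is
\begin{equation}\label{lin}
(\partial_t-\hat L)z_1=F_{\rm lin}(z),\qquad \partial_t(z_2/\hat P)=\frac\gamma\nu(z_1-z_2).
\end{equation}
Here $F_{\rm lin}$, the linear part of $F$, is built from multiplications and averages over $[0,m]$. It satisfies $|F_{\rm lin}(z)|\le C\|z\|/\ell$. Since $\hat L(1+m)\le C(1+m)$, the maximum principle holds for bounded weak solutions with locally finite energy. Exhaustion by balls and iteration give a unique such solution for each datum $z(-1)=f$ in $X=L^\infty(0,\infty)^2$.

For $0<h<1$, define
\[
(\cT_hf)(m)=h\,z(h^bm,-h).
\]
By scaling invariance and uniqueness, $\cT_h\cT_{h'}=\cT_{hh'}$.

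\subsection{Comparison with the Linearized Flow}

\begin{lm}\label{L15}
There are $\sigma\in(0,1)$ and $C_*$ such that the following statements hold for every $h\in(0,1)$.
\begin{enumerate}
\item[(i)] If $\|f_n\|\le1$ and $f_n\to0$ weakly-$*$, then $\limsup\|\cT_hf_n\|\le C_*h^\sigma$.
\item[(ii)] Let $\delta$ be small enough, depending on $h$. Suppose that $M^{-1/b}\le\delta$, and that $\|z\|\le\delta$ and $\|\psi\|\le1/2$ at $t=-1$. Then the strong solution exists on $[-1,-h]$, satisfies $\|z\|\le C_h\delta$ there, and
\[
\big\|h\,z(h^b\,\cdot\,,-h)-\cT_h[z(-1)]\big\|\le C_*h^\sigma\delta .
\]
\end{enumerate}
\end{lm}

\begin{proof}
Constants without a subscript do not depend on $h$.

\emph{Step 1: existence and bounds.} As long as $|\psi|\le1$, the maximum principle, \eqref{bdry} and $\kappa<1$ give
\[
\|z(t)\|\le C\Big(\delta+\int_{-1}^t(\|F\|+\|\partial_tz_2\|)\,ds\Big).
\]
By \eqref{Fest}, Gr\"onwall's inequality and continuity, we get $\|z\|\le C_h\delta$ and $|\psi|<1$ on $[-1,-h]$ for small $\delta$. Lemma \ref{L5} gives existence on this interval.

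Let $\Upsilon=(1+m)^{-1/b}$ and $\zeta=\sup_t|z_1(M,t)|$. We have $|L\Upsilon|\le C\Upsilon$ and $|F|+|\partial_tz_2|\le C_h\delta(\Upsilon+\delta)$. Comparison with
\[
\max(\delta,\zeta)+C_h\delta\big(e^{C(t+1)}\Upsilon+\delta(t+1)\big)
\]
yields
\[
|z_1|\le\max(\delta,\zeta)+C_h\delta(\Upsilon+\delta),\qquad |z_2|\le\delta+C_h\delta(\Upsilon+\delta).
\]
Insert these bounds in \eqref{bdry} and use $\langle\Upsilon\rangle_M\le C\delta$. This gives $\zeta\le C\delta+C_h\delta^2$. Hence, for small $\delta$,
\begin{equation}\label{far}
|z|/\delta\le C+C_h(1+m)^{-1/b}.
\end{equation}
The same bound holds for solutions of \eqref{lin} with $\|f\|\le\delta$.

\emph{Step 2: compactness.} Let $z^n$ be either a sequence of solutions of \eqref{lin}, or a sequence of perturbations as in (ii), divided by $\delta_n\to0$. Suppose that their data $f_n$ have norm at most $1$ and converge weakly-$*$ to $f$. Let $z$ solve \eqref{lin} with datum $f$. We claim that
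\begin{equation}\label{claim}
\limsup\|z^n(-h)-z(-h)\|\le Ch^{\sigma-1}.
\end{equation}

On bounded mass intervals, $\rho_n/\hat\rho$ and $r_n/\hat r$ tend uniformly to $1$, and the normalized nonlinear remainders tend uniformly to $0$. In Eulerian variables, $z_1^n$ is a bounded solution of a locally uniformly parabolic equation in divergence form, with locally bounded coefficients and source. Such solutions obey local energy bounds and interior H\"older estimates \cite[Ch.~III, Theorem 10.1]{LSU}.

So a subsequence of $z_1^n$ converges locally uniformly on $[0,\infty)\times(-1,-h]$, and weakly in the local energy space. The equation for $z_2^n$ gives weak-$*$ convergence at each time. The limit solves \eqref{lin} with datum $f$, and therefore equals $z$.

Choose $\sigma\in(0,1)$ with $\gamma\hat P/\nu\ge\sigma/\ell$. The second equation in \eqref{lin} gives, locally uniformly in $m$,
\[
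(z_2^n-z_2)(-h)=\frac{\hat P(-h)}{\hat P(-1)}\exp\Big(-\frac\gamma\nu\int_{-1}^{-h}\hat P\,dt\Big)(f_n-f)_2+o(1).
\]
The multiplier is at most $C(\ell(-1)/\ell(-h))^{1-\sigma}\le Ch^{\sigma-1}$. This proves \eqref{claim} on every bounded mass interval. For $m$ large, depending on $h$, it follows from \eqref{far}.

Statement (i) is the case $f=0$. If (ii) failed along a sequence $\delta_n\to0$, we would extract a weak-$*$ convergent subsequence of the normalized data. Applying \eqref{claim} to both the nonlinear and the linear solutions with these data gives a contradiction, once $C_*$ is large enough.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}

\emph{Step 1: spectral splitting.} By Lemma \ref{L15}(i) and weak-$*$ compactness, the image of the unit ball under $\cT_h$ is covered by finitely many balls of radius $Ch^\sigma$. We use Nussbaum's theorem \cite{Nu}: if for every $k$ the image of the unit ball under $T^k$ is covered by finitely many balls of radius $Cs^k$, then the spectrum of $T$ outside the closed disc of radius $s$ consists of isolated eigenvalues of finite algebraic multiplicity.

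Choose $\eta\in(0,\sigma)$ so that $\cT_{1/2}$ has no spectrum on the circle of radius $2^{-\eta}$. Let $\mathbb P$ be the spectral projection for the exterior of this circle. Its range $X_u$ has finite dimension. With $h=2^{-k}$ and $\mathcal A=h^{-\eta}\cT_h$, we have
\[
\|(\mathcal A|_{X_u})^{-1}\|\to0,\qquad \|\mathcal A(1-\mathbb P)\|\to0\qquad(k\to\infty).
\]
If $f_n\to0$ weakly-$*$ with $\|f_n\|\le1$, then $\limsup\|\mathbb Pf_n\|\le Ch^{\sigma-\eta}$ for all these $h$. So $\mathbb Pf_n\to0$. By weak-$*$ density, there is a linear map $\iota:X_u\to C_c^\infty(0,\infty)^2$ with $\mathbb P\iota=\mathrm{id}$.

Put $\Lambda=\|\iota\|+2$, and fix $h=2^{-k}$ so small that
\begin{equation}\label{choice}
\|(\mathcal A|_{X_u})^{-1}\|\le\tfrac12,\quad \Lambda\|\mathcal A(1-\mathbb P)\|\le\tfrac12,\quad (1+\|\mathbb P\|)C_*\Lambda h^{\sigma-\eta}\le\tfrac12 .
\end{equation}

\emph{Step 2: the data.} We choose $\delta$ small and then $M$ large. For $\xi$ in the closed unit ball of $X_u$, prescribe at $t=-1$
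\[
P=\chi(m/M)^\gamma\hat P+\delta(\iota\xi)_2,\qquad \Pi=\hat\Pi+\delta(\iota\xi)_1+c .
\]
Since $\kappa<1$, the boundary condition determines the constant $c$. It tends to $0$ as $M\to\infty$, uniformly in $\xi$. The position and velocity are given by
\[
r^3=3\int_0^m\frac{dm'}\rho,\qquad r^2v=\int_0^m\frac{P-\Pi}{\nu\rho}\,dm' .
\]
These data are admissible, because $P_m$ and $\Pi_m$ are bounded away from the centre and the data are smooth at the centre. They have the smoothness stated in the theorem. In the vacuum case, $(\rho^{\gamma-1})_r=(1-a)r^2P_m$ has a finite negative limit at the boundary.

\emph{Step 3: iteration.} As long as the solution exists, define
\[
f_n(m)=\delta^{-1}h^{n(1-\eta)}z(h^{nb}m,-h^n),\qquad \xi_0=\xi,\qquad \xi_n=\mathbb Pf_n\quad(n\ge1).
\]
Then $f_0=\iota\xi+o(1)$ as $M\to\infty$, so $\|f_0\|\le\Lambda$.

Suppose that $\|f_i\|\le\Lambda$ for all $i\le n$. Rescale the time $-h^n$ to $-1$ by \eqref{scal}. The mass becomes $Mh^{-nb}$, so Lemma \ref{L15}(ii) applies with $\Lambda\delta h^{n\eta}$ in place of $\delta$. Its hypothesis on $\psi$ holds for small $\delta$, because $\psi(-1)=O(\delta)$ and the earlier steps change $\psi$ by at most $C_h\Lambda\delta\sum_ih^{i\eta}$. Thus $f_{n+1}$ is defined, and
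\[
\|f_{n+1}-\mathcal Af_n\|\le C_*\Lambda h^{\sigma-\eta}.
\]
By \eqref{choice}, and for $M$ large,
\begin{equation}\label{step}
\|(1-\mathbb P)f_{n+1}\|\le1,\qquad \|\xi_{n+1}-\mathcal A\xi_n\|<1 .
\end{equation}
In particular, $\|\xi_{n+1}\|\le1$ implies $\|f_{n+1}\|\le\Lambda$, and the iteration continues.

\emph{Step 4: choice of $\xi$.} If $X_u=\{0\}$, no choice is needed. Otherwise, let $\Omega_0$ be the open unit ball of $X_u$, and put
\[
\Omega_{n+1}=\{\xi\in\Omega_n:\|\xi_{n+1}\|<1\}.
\]
By Step 3 and Lemma \ref{L5}, $\xi_{n+1}$ is continuous on $\overline{\Omega}_n$. Assume inductively that $\|\xi_n\|=1$ on $\partial\Omega_n$. There $\|\mathcal A\xi_n\|\ge2$. By \eqref{step}, the segment from $\mathcal A\xi_n$ to $\xi_{n+1}$ stays outside the closed unit ball. Hence $\|\xi_{n+1}\|=1$ on $\partial\Omega_{n+1}$, and the Brouwer degrees satisfy
\[
\deg(\xi_{n+1},\Omega_{n+1},0)=\deg(\xi_{n+1},\Omega_n,0)=\pm\deg(\xi_n,\Omega_n,0)\ne0 .
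\]
The nested compact sets $\overline{\Omega}_n$ are therefore nonempty. Choose $\xi$ in their intersection.

The corresponding strong solution exists on $[-1,0)$. By Lemma \ref{L15}(ii), it satisfies $\|z(t)\|\le C\tau^{\eta-1}$. In view of \eqref{ref},
\[
\tau P(0,t)\to\varrho(0)^\gamma,\qquad \tau\|D(t)\|\le C .
\]
A translation in time and the scaling \eqref{scal} normalize the initial time and radius. This proves the theorem.\hfill$\square$

\end{document}
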